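\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\jobs}{\mathcal{J}}
\newcommand{\machs}{\mathcal{M}}

\begin{document}
\title{The Approximation Threshold of Vector Scheduling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study vector scheduling, where jobs with demands in $d$ dimensions are assigned to identical machines and the largest load of any machine in any dimension is minimized.
The problem admits $O(\log d/\log\log d)$-approximations.
The best lower bounds so far were $(\log d)^{1-\varepsilon}$, under an assumption on randomized quasi-polynomial time, and powers of $\log\log d$, under $\mathrm{P}\neq\mathrm{NP}$.

We close this gap, including the leading constant.
For every $\varepsilon>0$, it is NP-hard to approximate vector scheduling within $(1-\varepsilon)\ln d/\ln\ln d$, and a deterministic polynomial-time algorithm achieves $(1+o(1))\ln d/\ln\ln d$.
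\end{abstract}

\section{Introduction}
Vector scheduling is the multidimensional form of makespan minimization on identical machines.
Every job needs a certain amount of each of $d$ resources, and the jobs have to be distributed so that no resource is used heavily on any machine.
The model applies whenever a single number does not describe a job well, for instance when database queries or virtual machines compete for processor time, memory and bandwidth.

Chekuri and Khanna \cite{CK} began the study of its approximability in 1999.
The upper bound has since come down to $O(\log d/\log\log d)$ \cite{HS,IKKP}, which can even be achieved online.
It has remained open whether an offline algorithm can do better.
The known lower bounds \cite{Sandeep} leave room for a factor such as $\log d/(\log\log d)^{10}$, and if only $\mathrm{P}\neq\mathrm{NP}$ is assumed, they do not exclude $(\log d)^{0.01}$.
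The aim of this paper is to determine the best possible factor.

Our starting point is an idea that Jansen, Maack and M\"acker \cite{JMM} used for a different problem, scheduling with setup times.
They form many job classes from one gap instance and give each class its own permutation of the machines, so that an unknown solution loads all machines evenly.
Their permutations are random, and they are enforced by making machines ineligible for jobs.
On identical machines this is not possible.
We show that translations in a finite affine space also spread the load, and that they can be enforced with few dimensions.

\subsection{Model \& Notation}
An instance consists of a set $\jobs$ of jobs, a set $\machs$ of $m\le|\jobs|$ identical machines, and a vector $p_j\in\mathbb{Q}_{\ge0}^d$ for each job $j$.
The number $d$ is part of the input.
A \emph{schedule} is a map $\sigma:\jobs\to\machs$.
The \emph{load} of machine $i$ in dimension $k$ is $L_{ik}=\sum_{j\in\sigma^{-1}(i)}p_{jk}$, and we minimize the \emph{makespan} $\max_{i,k}L_{ik}$.
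If all vectors lie in $\{0,1\}^d$, we identify a dimension with the set of jobs that have a $1$ in it.

\subsubsection{Further Notions}
An \emph{$\alpha$-approximation} is a polynomial-time algorithm whose makespan is at most $\alpha$ times the optimum.
Approximation factors are functions of $d$, and we consider them for large $d$.
We write $[k]=\{1,\dots,k\}$, and $\log$ has base $2$.

\subsection{Related Work}
\emph{Algorithms.}
Chekuri and Khanna \cite{CK} give an approximation scheme for fixed $d$ and an $O(\log^2 d)$-approximation in general.
Bansal et al.\ \cite{BOVZ} show that the running time of such schemes is essentially doubly exponential in $d$.
Meyerson, Roytman and Tagiku \cite{MRT} obtain the factor $O(\log d)$.
Harris and Srinivasan \cite{HS} reach $O(\log d/\log\log d)$, even on unrelated machines.
Im et al.\ \cite{IKKP} prove that $\Theta(\log d/\log\log d)$ is the optimal competitive ratio online.
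Recent work treats variants with small demands \cite{ADS} and with time intervals \cite{Hwang}.

\emph{Hardness.}
Constant factors are ruled out in \cite{CK} unless $\mathrm{NP}=\mathrm{ZPP}$.
The work closest to ours is due to Sandeep \cite{Sandeep}.
He excludes the factor $(\log d)^{1-\varepsilon}$ unless $\mathrm{NP}\subseteq\mathrm{ZPTIME}(n^{\mathrm{polylog}\,n})$, and he proves NP-hardness for every fixed power of $\log\log d$.
As in these papers, our dimensions are sets of pairwise conflicting jobs.
A lower bound of order $\log n/\log\log n$ is known for congestion minimization in directed graphs, under an assumption stronger than $\mathrm{P}\ne\mathrm{NP}$ \cite{CGKT}.
There the available choices differ from one request to the next, whereas our machines are interchangeable.

\emph{Techniques.}
Besides the permuted classes of \cite{JMM}, we draw on several older ideas.
Conflicts between inconsistent labels go back to Feige et al.\ \cite{FGLSS}.
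Khanna, Linial and Safra \cite{KLS} use cyclic shifts to turn one solution into a partition of all vertices of a graph.
Our passage from intersecting pairs of lines to common points is in the spirit of low-degree tests \cite{RS}.
The dimensions are generated by two-point sampling \cite{CG} and universal hashing \cite{CW}, similarly to the splitters of \cite{NSS}.

\subsection{Our Results}
In Section~\ref{sec:alg}, we give a deterministic $(1+o(1))\ln d/\ln\ln d$-approximation.
It refines the approach of \cite{IKKP} and serves to fix the leading constant.
Section~\ref{sec:hard} contains the main result: approximating within $(1-\varepsilon)\ln d/\ln\ln d$ is NP-hard for every $\varepsilon>0$.
The reduction is deterministic and uses only $0/1$ vectors.
Hence, unless $\mathrm{P}=\mathrm{NP}$, the best factor for vector scheduling is $(1\pm o(1))\ln d/\ln\ln d$.
It also follows that the algorithm of \cite{HS} for unrelated machines is optimal up to a constant factor.

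\section{Approximation Algorithm}
\label{sec:alg}
Both $\max_{j,k}p_{jk}$ and $\max_k\frac1m\sum_jp_{jk}$ are lower bounds on the optimum.
We scale the instance so that the larger one equals $1$.
A set of jobs has \emph{density} at most $\lambda$ if its total demand is at most $\lambda m$ in every dimension.
Following \cite{IKKP}, we schedule most jobs by a derandomized uniform assignment and the rest greedily.
A second round in between yields the constant $1$.

\begin{lemma}\label{lem:round}
Let $c\ge3$ and $B\ge1$ be integers.
Given a set of jobs of density at most $\lambda$, we can in polynomial time schedule a subset with makespan at most $B$ such that the remaining jobs have density at most $Bd\,e^{\lambda c}c^{-B}$.
\end{lemma}
\begin{proof}
For a schedule $\sigma$ of the given jobs, let
\[
\Phi=\sum_{i,k}\ \prod_{j\in\sigma^{-1}(i)}\bigl(1+(c-1)p_{jk}\bigr).
\]
If $\sigma$ is uniformly random, then $\EE[\Phi]=\sum_{i,k}\prod_j(1+(c-1)p_{jk}/m)\le md\,e^{\lambda c}$.
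The conditional expectations after fixing some jobs have the same product form.
So we can fix the jobs one at a time and obtain a schedule with $\Phi\le md\,e^{\lambda c}$.

Let $\Lambda_i=\max_kL_{ik}$.
As $c^x\le1+(c-1)x$ on $[0,1]$, we have $\sum_ic^{\Lambda_i}\le\Phi$.
We remove all jobs from the machines with $\Lambda_i>B$.
The function $xc^{-x}$ decreases for $x\ge1$, so in each dimension the removed demand is at most $\sum_{i:\Lambda_i>B}\Lambda_i\le Bc^{-B}\Phi$.
\end{proof}

Let $d$ be large and $\delta=(\ln\ln d)^{-1/2}$.
The algorithm combines three partial schedules:
\begin{enumerate}
\item Apply Lemma~\ref{lem:round} with $c_1=\lceil\ln d/\ln\ln d\rceil$ and $B_1=\lceil(1+3\delta)\ln d/\ln c_1\rceil$.
\item Apply it to the remaining jobs with $c_2=\lceil d^\delta\rceil$ and $B_2=\lceil3/\delta\rceil$.
\item Place each job that is still left on a machine for which the sum of $\|p_j\|_1$ over the jobs received in this step is smallest.
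\end{enumerate}
After the first step, the density is at most $B_1e^{c_1}d^{-3\delta}\le d^{-\delta}$, since $B_1$ and $e^{c_1}$ are both at most $d^\delta$.
After the second step, it is at most $B_2e^2d^{-2}\le1/d$.
The jobs of the third step thus have total $\ell_1$-norm at most $m$.
Each of them joins a machine whose sum is at most $1$, so this step adds at most $2$ to any load.
The makespan is at most $B_1+B_2+2$, which gives the following.

\begin{theorem}\label{thm:alg}
Vector scheduling admits a deterministic approximation algorithm with factor $(1+o(1))\ln d/\ln\ln d$.
\end{theorem}

\section{Hardness of Approximation}
\label{sec:hard}
We now prove that Theorem~\ref{thm:alg} cannot be improved.

\begin{theorem}\label{thm:hard}
For every $\varepsilon\in(0,1)$, it is NP-hard to approximate vector scheduling within $(1-\varepsilon)\ln d/\ln\ln d$.
This holds even if all vectors lie in $\{0,1\}^d$.
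\end{theorem}

We reduce from \textsc{LabelCover}.
An instance is a bipartite multigraph $(U,V,E)$ without isolated vertices, two label sets $\Sigma,\Sigma'$, and a map $\pi_e:\Sigma\to\Sigma'$ for every edge $e$.
A labeling $\varphi$ maps $U$ to $\Sigma$ and $V$ to $\Sigma'$.
It satisfies $e=(u,v)$ if $\pi_e(\varphi(u))=\varphi(v)$.
The \emph{value} is the largest fraction of edges satisfied by one labeling.
We need the following known consequence of \cite{MR} and \cite{DS}.

\begin{lemma}[\cite{MR,DS}]\label{lem:lc}
For every constant $\gamma>0$, a \textsc{3Sat} formula of sufficiently large size $n$ can be transformed in polynomial time into a \textsc{LabelCover} instance with $|\Sigma|,|\Sigma'|\le2^{(\log n)^{\gamma/2}}$.
Its value is $1$ if the formula is satisfiable (\textsc{Yes}-instance) and at most $(\log n)^{-6}$ otherwise (\textsc{No}-instance).
\end{lemma}
\begin{proof}
For an absolute constant $C$ and any $\delta=\delta(n)\le1/2$, Moshkovitz and Raz \cite{MR} construct instances with $(n/\delta)^{O(1)}$ edges and at most $2^{\delta^{-C}}$ labels, in time polynomial in these quantities.
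The value is $1$ if the formula is satisfiable and at most $\delta$ otherwise.
Dinur and Steurer \cite{DS} show that the $t$-fold parallel repetition of an instance of value at most $\delta$ has value at most $(4\delta)^{t/4}$.
Take $\delta=(\log n)^{-\gamma/(4C)}$ and a sufficiently large constant $t$.
\end{proof}

The idea of the reduction is as follows.
We want a gap of $1$ versus $B$ with only about $B^B$ dimensions.
If there is one job per vertex and label, a satisfying labeling tells us which jobs to put on one machine, but not where to put the others.
As in \cite{JMM}, we therefore create many classes and let each one permute the machines differently.
The machines are the points of an affine space, and the class of a vertex $u$ and a direction $a$ is translated by $\varphi(u)a$.
Every machine then receives a shifted copy of the labeling.

An arbitrary schedule need not look like this.
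However, every job determines a line, namely the set of machines to which some label would send it.
We force many of the lines on a machine to pass through a few common points.
Relative to these points, the jobs encode labels again.
There are few enough such points that we can afford to enumerate them.
The proof has four steps:
\begin{enumerate}
\item Define the jobs, a family of tests, and the dimensions belonging to each test.
\item Show that a machine with load less than $B$ nearly passes every test.
\item Use one kind of test to find the common points.
\item Use the other kind to extract a good labeling.
\end{enumerate}

\subsection{Construction}

\paragraph{Parameters.}
Fix a rational $\gamma\in(0,\varepsilon/6]$ and an instance from Lemma~\ref{lem:lc}.
For a constant $K$ to be chosen in Lemma~\ref{lem:size}, set
\[
B=\lceil K\log n/\log\log n\rceil,\qquad r=\lceil B^{1-\gamma}\rceil,
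\]
and let $q$ be a prime with $2^{B^\gamma}\le q\le2^{B^\gamma+2}$.
Throughout, $n$ is large in terms of $\gamma$ and $K$.
Then $\sqrt{\log n}\le B\le\log n$ and $|\Sigma|\le q=n^{o(1)}$.
We will often use that $q$ exceeds any fixed power of $B$.
By duplicating labels, we assume $\Sigma=\FF_q$.

\paragraph{Machines and Jobs.}
The machines are the points of $\machs=\FF_q^4$.
Let $A$ contain one nonzero vector from each one-dimensional subspace of $\FF_q^4$.
Its elements are called \emph{directions}, and $|A|=(q^4-1)/(q-1)$.
For each $u\in U$ and $a\in A$, there is a \emph{class} $(u,a)$ consisting of the $m$ jobs $(u,a,x)$ with $x\in\FF_q^4$.
The \emph{line} of job $(u,a,x)$ is $x+\FF_qa$.

For a \textsc{Yes}-instance with satisfying labeling $\varphi$, the \emph{intended schedule} sends job $(u,a,x)$ to machine $x-\varphi(u)a$.
It gives every machine exactly one job of every class.

\paragraph{Tests.}
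A \emph{test} has a list of entries, a symmetric \emph{clash} relation on the entries, and a parameter $\mu\in[1/B,1]$.
An entry is a pair $(e,a)$ of an edge $e=(u,v)$ and a direction $a$.
It refers to the class $(u,a)$ and assigns \emph{keys} to some jobs of this class.
There are two kinds of tests.
\begin{itemize}
\item For every two-dimensional subspace $P$, there is a \emph{plane test} with $\mu=1/4$.
Its entries are all $(e,a)$ with $e\in E$ and $a\in A\cap P$.
The job $(u,a,x)$ gets the coset $x+P$ as its key.
Two entries clash if they have the same direction.

\item For every $v\in V$ and every set $I$ of at most $r$ points, there is a \emph{label test} with $\mu=B^{-3\gamma}$.
Its entries are all $(e,a)$ with $e$ incident to $v$ and $a\in A$.
A job $(u,a,x)$ gets a key only if its line meets $I$.
In this case, let $i$ be the first point of $I$ on the line, in a fixed order of $\FF_q^4$, and write $x=i+ya$.
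We call $y$ the \emph{$I$-label} of the job, and entry $(e,a)$ assigns it the key $(i,\pi_e(y))$.
Entries with directions $a,a'$ clash if $a=a'$ or if $\mathrm{span}(a,a')$ contains the difference of two distinct points of $I$.
\end{itemize}
In both kinds, entries that refer to the same class clash.

\begin{lemma}\label{lem:tests}
Every test has the following properties.
\begin{enumerate}
\item Two independent uniformly random entries clash with probability at most $B^{-5}$.
\item If two entries do not clash and assign keys to two jobs that share a machine in the intended schedule, then these keys are equal.
\end{enumerate}
\end{lemma}
\begin{proof}
In a plane test, the clash probability is $1/(q+1)$, and every key on machine $i$ equals $i+P$.

Consider a label test and a nonzero vector $\Delta$.
If $\Delta\in\mathrm{span}(a,a')$, then $a$ is parallel to $\Delta$ or $a'$ lies in the two-dimensional space $\mathrm{span}(a,\Delta)$.
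This has probability at most $(q+2)/|A|$.
So the clash probability is at most $(1+r^2(q+2))/|A|\le B^{-5}$.

Now let $(e,a)$ and $(e',a')$ be entries that do not clash, with $e=(u,v)$ and $e'=(u',v)$.
Suppose that their jobs $(u,a,i+ya)$ and $(u',a',i'+y'a')$, with $i,i'\in I$, share a machine.
Then
\[
i+(y-\varphi(u))a=i'+(y'-\varphi(u'))a'.
\]
Hence $i-i'\in\mathrm{span}(a,a')$, which forces $i=i'$.
As $a$ and $a'$ are linearly independent, we get $y=\varphi(u)$ and $y'=\varphi(u')$.
Both keys are therefore $(i,\varphi(v))$.
\end{proof}

\paragraph{Dimensions.}
Every class is a dimension.
To define the others, let $N=n^{O(1)}$ be an upper bound on $65B^2$, on $|V|$, on the numbers of jobs and plane tests, and on the numbers of entries and keys of any test.
The exponent of $N$ depends on $\gamma$ but not on $K$.
Let $Q$ be a prime with $N\le Q\le2N$.

Consider a test with parameter $\mu$, and set $M=\lceil64B/\mu\rceil$ and $R=1040B$.
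We identify its keys with elements of $\{0,\dots,Q-1\}$.
We extend its list to length $Q$ by repeating the whole list as often as possible and filling the rest with dummies, which assign no keys and clash with nothing.
At most half of the extended list consists of dummies.
We use three kinds of objects.
\begin{itemize}
\item A \emph{sample} is given by $\alpha,\beta\in\FF_Q$.
It consists of the entries $z_1,\dots,z_M$, where $z_t$ is entry number $\alpha+t\beta$ of the extended list.
For random $\alpha,\beta$, these are uniform and pairwise independent.
\item A \emph{hash function} is a map $h(\kappa)=((\alpha'\kappa+\beta')\bmod Q)\bmod R$ with $\alpha',\beta'\in\FF_Q$ and $\alpha'\ne0$.
A random one maps two distinct keys to the same value with probability at most $1/R$ \cite{CW}.
\item A \emph{table} is a partial map $f:\{0,\dots,R-1\}\to[M]$ defined on at most $B$ values.
\end{itemize}
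For every sample in which no two positions hold clashing entries, every hash function $h$ and every table $f$, we create the dimension
\[
\{\,j:\text{for some }b,\text{ entry }z_{f(b)}\text{ assigns to }j\text{ a key }\kappa\text{ with }h(\kappa)=b\,\}.
\]

\begin{lemma}\label{lem:size}
For a suitable constant $K$, there are at most $B^{(1+5\gamma)B}$ dimensions, and the instance can be built in polynomial time.
\end{lemma}
\begin{proof}
We have $M\le65B^{1+3\gamma}$, so a test creates at most $Q^42^RM^B\le N^42^{O(B)}B^{(1+3\gamma)B}$ dimensions.
There are at most $(q^4+1)^r=2^{O(B)}$ sets $I$, and thus at most $N2^{O(B)}$ tests.
The total is at most $N^52^{O(B)}B^{(1+3\gamma)B}$.
Since $B\log B=(1\pm o(1))K\log n$, we can choose $K$ such that $N^5\le B^{\gamma B}$.
For large $n$, the factor $2^{O(B)}$ is at most $B^{\gamma B}$ as well.
Finally, $B^{O(B)}=n^{O(1)}$, so all objects can be enumerated in polynomial time.
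\end{proof}

\begin{lemma}\label{lem:yes}
For a \textsc{Yes}-instance, the intended schedule has makespan $1$.
\end{lemma}
\begin{proof}
The load is $1$ in the dimension of each class.
Suppose that two jobs of a test dimension share a machine, and let $b$ and $b'$ be the values through which they belong to the dimension.
The jobs lie in different classes, so $f(b)\ne f(b')$.
The entries $z_{f(b)}$ and $z_{f(b')}$ do not clash, and by Lemma~\ref{lem:tests} the two keys are equal.
This gives $b=b'$, a contradiction.
\end{proof}

\subsection{From Schedules to Labelings}
For the next three lemmas, we fix a schedule with makespan less than $B$.
Note that every machine holds fewer than $B$ jobs of each class.

\paragraph{Weights of Keys.}
Let $S$ be a set of jobs on a common machine, and consider a test.
The \emph{weight} $w(\kappa)$ of a key $\kappa$ is the expected number of jobs in $S$ to which a uniformly random entry of the original list assigns $\kappa$.
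The following lemma says that the weight cannot be spread over many keys.

\begin{lemma}\label{lem:light}
In a test with parameter $\mu$, the keys of weight at most $\theta=\mu/(1040B)$ have total weight less than $\mu$.
\end{lemma}
\begin{proof}
Suppose not.
Passing to the extended list multiplies all weights by a common factor in $[1/2,1]$, and we use these new weights below.
As $\theta\le\mu/2$, we can select keys of weight at most $\theta$ whose total weight $W$ lies in $[\mu/2,\mu]$.
From $64B\le M\mu\le65B$ we get
\[
MW\ge32B,\qquad MW/R\le1/16,\qquad M\theta\le1/16.
\]
Draw a sample and a hash function independently at random.
A \emph{hit} is a pair $(t,j)$ such that $j\in S$ and $z_t$ assigns a selected key to $j$.
A \emph{collision} is a pair of hits at different positions $t$ whose keys have the same hash value.
We bound the probabilities of three bad events.

First, the numbers of hits at the $M$ positions are pairwise independent, have mean $W$, and are at most $B$.
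Their sum has mean $MW$ and variance at most $BMW$.
By Chebyshev's inequality, it is less than $MW/2$ with probability at most $4B/(MW)\le1/8$.

Second, summing over the selected keys, the expected number of collisions is at most
\[
\frac{M^2}{2}\Bigl(\sum_\kappa w(\kappa)^2+\frac{W^2}{R}\Bigr)\le\frac{MW}{2}\Bigl(M\theta+\frac{MW}{R}\Bigr)\le\frac{MW}{16}.
\]
So there are more than $MW/8$ collisions with probability at most $1/2$.

Third, by Lemma~\ref{lem:tests} and $M\le65B^2$, two positions hold clashing entries with probability at most $M^2B^{-5}\le1/8$.

Fix an outcome in which none of these events occurs, and delete one hit from each collision.
At least $3MW/8\ge B$ hits remain, and we keep $B$ of them.
They belong to $B$ distinct jobs, because different positions refer to different classes.
Kept hits with the same hash value have the same position, so mapping hash values to positions defines a table.
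The corresponding dimension contains $B$ jobs of $S$, which contradicts the bound on the makespan.
\end{proof}

\paragraph{Common Points.}
We give each job of class $(u,a)$ the \emph{mass} $\deg(u)/(|E||A|)$.
This is the probability that a uniformly random pair from $E\times A$ refers to its class.
We write $\omega(\cdot)$ for the mass of a job or a set of jobs.
All jobs together have mass $m$, and no job has mass more than $1$.
Hence there is a set $S$ of jobs on a common machine with $1\le\omega(S)\le2$, which we now fix.

For a set $I$ of points, let $S_I$ be the set of jobs in $S$ whose line meets $I$.
For a point $i$, let $\omega_i=\omega(S_{\{i\}})$.
The jobs of $S$ with any given direction have mass at most $B/|A|$.
This has two consequences.
First, a proper subspace $H$ of $\FF_q^4$ contains at most a $1/q$ fraction of the directions, so
\begin{equation}\label{eq:subspace}
\omega(\{j\in S:\text{the direction of }j\text{ lies in }H\})\le B/q.
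\end{equation}
Second, two distinct points lie on only one line, so inclusion--exclusion gives
\begin{equation}\label{eq:union}
\omega(S_I)\ge\sum_{i\in I}\omega_i-|I|^2B/|A|.
\end{equation}

\begin{lemma}\label{lem:points}
There is a set $I$ of at most $r$ points with $\omega(S_I)\ge B^{-2\gamma}/2$.
\end{lemma}
\begin{proof}
Call a point $i$ \emph{big} if $\omega_i\ge B^{-1-\gamma}$, \emph{small} if $\omega_i<B^{-4}$, and \emph{medium} otherwise.
If there are $r$ big points, they form a suitable set by (\ref{eq:union}).
Otherwise, let $I$ be the set of all big points and $S_0=S\setminus S_I$.
It suffices to show $\omega(S_0)<1/2$, so assume $\omega(S_0)\ge1/2$.

Say that two jobs of $S_0$ \emph{cross} if they have different directions and their lines intersect.
They then cross at a unique point, which is not big.
Let $X$ be the sum of $\omega(j)\omega(j')$ over all ordered crossing pairs.
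We derive contradictory bounds on $X$.

\emph{Lower bound.}
Let $w_P$ denote the weights with respect to $S_0$ in the plane test of $P$, and let $W_P$ be their sum.
Choose $P$ uniformly at random.
A random entry of its test is then uniform in $E\times A$, so $\EE[W_P]=\omega(S_0)\ge1/2$.
By Lemma~\ref{lem:light}, the keys of weight more than $\theta=1/(4160B)$ have total weight at least $W_P-1/4$.
Hence
\[
\EE\Bigl[\sum_\kappa w_P(\kappa)^2\Bigr]\ge\theta/4.
\]
To interpret the left side, draw two independent entries of the test of $P$.
The left side is the expected number of pairs of jobs from $S_0$, one from the class of each entry, that have equal keys.
The two directions coincide with probability $1/(q+1)$, and this case contributes at most $B^2/q$.
By symmetry, each ordered pair $(a,a')$ of distinct directions occurs with probability
\[
\frac{q}{q+1}\cdot\frac{1}{|A|(|A|-1)}\le\frac1{|A|^2}.
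\]
In this case $P=\mathrm{span}(a,a')$, so equal keys mean that the jobs cross.
The two edges are uniform and independent of the directions.
Therefore $X\ge\theta/4-B^2/q=\Omega(1/B)$.

\emph{Upper bound.}
By (\ref{eq:union}) and $\omega(S)\le2$, the values $\omega_i$ of any set of at most $4B^4$ points sum to at most $3$.
So fewer than $4B^4$ points are medium, and their values sum to at most $3$.
Crossings at medium points thus contribute at most $\sum_{i\text{ medium}}\omega_i^2\le3B^{-1-\gamma}$ to $X$.

Let $X'$ be the contribution of the crossings at small points.
Consider the quadruples $(j_1,j_2,j_3,j_4)$ in which any two cyclically consecutive jobs cross at a small point.
Let $Y$ be the sum of $\prod_k\omega(j_k)$ over these quadruples.
Two applications of the Cauchy--Schwarz inequality give the usual bound for closed walks of length four,
\[
Y\ge(X')^4/\omega(S_0)^4\ge(X')^4/16.
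\]
If the four directions $a_1,\dots,a_4$ are linearly dependent, one of the last three lies in the span of its predecessors.
By (\ref{eq:subspace}), such quadruples contribute at most $3\cdot2^3B/q$ to $Y$.

If the directions are independent, let $x_k$ be the point at which $j_k$ and $j_{k+1}$ cross, with indices modulo $4$.
The vectors $x_k-x_{k-1}\in\FF_qa_k$ sum to zero, so all of them vanish.
Hence the lines of $j_3$ and $j_4$ pass through the small point at which $j_1$ and $j_2$ cross.
Such quadruples contribute at most $X'B^{-8}$.
Altogether,
\[
(X')^4/16\le X'B^{-8}+24B/q,
\]
which implies $X'<B^{-2}$ for large $B$.
We conclude $X\le3B^{-1-\gamma}+B^{-2}=o(1/B)$, contradicting the lower bound.
\end{proof}

\paragraph{Extracting a Labeling.}
It remains to apply the label tests of this set $I$.

\begin{lemma}\label{lem:no}
The \textsc{LabelCover} instance has value at least $B^{-5}$.
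\end{lemma}
\begin{proof}
Take $I$ from Lemma~\ref{lem:points} and let $\mu=B^{-3\gamma}$.
For $v\in V$, let $W_v\le B$ be the total weight, with respect to $S$, of the keys in the label test of $v$ and $I$.
If $v$ is the endpoint of a uniformly random edge, then $\EE[W_v]=\omega(S_I)\ge2\mu$.
So $W_v\ge\mu$ holds with probability at least $\mu/B\ge B^{-2}$.
By Lemma~\ref{lem:light}, each such $v$ has a key $(i_v,\beta_v)$ of weight more than $\mu/(1040B)\ge B^{-2}$.
We label $v$ with $\beta_v$.

To label $u\in U$, choose a direction $a$ uniformly at random, and then a uniformly random job of $S$ in class $(u,a)$.
If there is such a job and its line meets $I$, we use its $I$-label.
This label does not depend on any edge.
All labels not specified so far are arbitrary.

Given $a$, each job of $S$ in class $(u,a)$ is chosen with probability at least $1/B$.
If the entry $(e,a)$ with $e=(u,v)$ assigns the key $(i_v,\beta_v)$ to the chosen job, then $e$ is satisfied.
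So for every $v$ with $W_v\ge\mu$, the expected fraction of satisfied edges at $v$ is at least $B^{-2}/B$.
Overall, the expected fraction is at least $B^{-2}\cdot B^{-3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Using Lemma~\ref{lem:size}, we add empty dimensions until $d=B^{\lceil(1+5\gamma)B\rceil}$, which is polynomial in $n$.
Since $\ln\ln d\ge\ln B$, we have
\[
(1-\varepsilon)\frac{\ln d}{\ln\ln d}\le(1-\varepsilon)(1+6\gamma)B<B.
\]
For a \textsc{Yes}-instance, the optimal makespan is $1$ by Lemma~\ref{lem:yes}.
A \textsc{No}-instance has value at most $(\log n)^{-6}<B^{-5}$, so by Lemma~\ref{lem:no} every schedule has makespan at least $B$.
An approximation algorithm with factor $(1-\varepsilon)\ln d/\ln\ln d$ would therefore decide \textsc{3Sat} in polynomial time.
\end{proof}

\end{document}
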